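\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
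\newcommand{\DF}{\operatorname{DF}}

\title[The K\"ahler--Yang--Mills equations at weak coupling]{A Hitchin--Kobayashi correspondence for the K\"ahler--Yang--Mills equations at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

This paper deals with the existence problem for the coupled equations introduced in the thesis of Garcia-Fernandez \cite{GF} and in \cite{AGG}. Let $X$ be a compact connected K\"ahler manifold of dimension $n\geq2$ with a fixed K\"ahler class. Let $G$ be a compact connected Lie group with an invariant inner product on its Lie algebra, and let $E$ be a holomorphic principal $G^c$-bundle over $X$. The \emph{coupled equations}, for a K\"ahler metric $\omega$ in the class and a reduction $H$ of $E$ to $G$, are
\begin{equation}\label{eq:KYM}
\left.\begin{array}{l}
\Lambda_\omega F_H=z\\
S_\omega-\alpha\,|F_H|^2_\omega=c
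\end{array}\right\}.
\end{equation}
Here $S_\omega$ is the scalar curvature, and the central element $z$ and the constant $c$ are topological. The second equation is written $\alpha_0S_\omega+\alpha_1\Lambda^2_\omega(F_H\wedge F_H)=\mathrm{const}$ in \cite{GF}. Given the first equation the two forms are equivalent, with $\alpha$ a fixed positive multiple of $\alpha_1/\alpha_0$.

The main theorem of \cite{GF} solves \eqref{eq:KYM} for $0<\alpha\ll1$ when $X$ is a polarised manifold with a constant scalar curvature K\"ahler (cscK) metric, $\operatorname{Aut}X$ is finite and $E$ is stable. The deformation theory of \cite[\S4]{AGG} extends this to polystable bundles over cscK manifolds without Hamiltonian Killing fields, and uses extremal pairs to treat symmetries of the bundle. Deformations of the complex structure at fixed $\alpha$ are studied in \cite{GT}, and explicit solutions are found in \cite{KT}. More recently, Futaki and Shi \cite{FS} computed the slope of the associated energy along certain rays. Pingali and Yao \cite{PY} proved uniqueness, and a lower bound for the energy, for simple vector bundles when $\operatorname{Aut}X$ is discrete.

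We give a necessary and sufficient condition for existence on a cscK manifold, with no hypothesis on $\operatorname{Aut}X$ or on $E$. The obstruction comes from all the automorphisms of $X$, including those which do not lift to $E$. Let $\Gamma\subset\operatorname{Aut}X$ be the connected group generated by the holomorphic vector fields with zeros. If $E$ is polystable, we say that a cscK metric $\omega$, with Hermite--Yang--Mills (HYM) reduction $H$, is \emph{adapted to $E$} if
\[
\int_Xh\,|F_H|^2_\omega\,\omega^n=0\qquad\text{for every Killing potential $h$ of $\omega$ with mean zero.}
\]
In the polarised case we attach to each $1$-parameter subgroup $\lambda$ of $\Gamma$ a weight $W(\lambda)$, defined by Chern numbers in \S\ref{sec:weights}.

\begin{main}\label{thm:A}
Suppose that the K\"ahler class contains a cscK metric. The following are equivalent.
\begin{enumerate}
\item[(a)] The equations \eqref{eq:KYM} have a solution for some $\alpha>0$.
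\item[(b)] They have a solution for every sufficiently small $\alpha>0$.
\item[(c)] $E$ is polystable and some cscK metric in the class is adapted to $E$.
\end{enumerate}
If the class is $2\pi c_1(L)$ for an ample line bundle $L$, they are also equivalent to:
\begin{enumerate}
\item[(d)] $E$ is polystable and $W(\lambda)\geq0$ for every $1$-parameter subgroup $\lambda$ of $\Gamma$, with equality only if $\lambda$ is equivalent to a subgroup which lifts to $E$.
\end{enumerate}
The solutions in \textup{(b)} can be chosen to converge smoothly to the metric in \textup{(c)} as $\alpha\to0$.
\end{main}

For instance, a stable $SL(2,\CC)$-bundle over $\PP^n$ satisfies these conditions exactly when its divisor of jumping lines is polystable in the sense of Geometric Invariant Theory (Proposition~\ref{prop:jump}). The implication (a)$\Rightarrow$(c) rests on the next result, which holds in any K\"ahler class and for any positive coupling. It removes both hypotheses from the uniqueness theorem of \cite{PY}.

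\begin{main}\label{thm:B}
Suppose that \eqref{eq:KYM} has a solution with $\alpha>0$. Then the solution is unique up to automorphisms of $E$ covering elements of $\Gamma$, and the energy is coercive modulo these automorphisms. In the polarised case, $(X,L,E)$ is $\alpha$-polystable in the sense of Definition~\ref{def:stab}.
\end{main}

The last assertion is a corrected form of the conjecture made in \cite{GF}. A correction is needed: with the numerical invariant proposed there, the conjecture is false (Proposition~\ref{prop:false}). Together, the two theorems give a Hitchin--Kobayashi correspondence.

\begin{maincor}\label{cor:HK}
Let $(X,L)$ admit a cscK metric. For every $E$ there is $\varepsilon>0$ such that, for $0<\alpha<\varepsilon$, the equations \eqref{eq:KYM} have a solution if and only if $(X,L,E)$ is $\alpha$-polystable.
\end{maincor}

One would like the existence theorem, or at least the correspondence, to hold for all $\alpha>0$. Both extensions are false.

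\begin{main}\label{thm:C}
\textup{(i)} Let $X$ be the Fermat quintic surface and $L=K_X$, so that $X$ is K\"ahler--Einstein and $\operatorname{Aut}X$ is finite. For every $\alpha>0$ there is a stable bundle over $X$ for which \eqref{eq:KYM} has no solution.

\textup{(ii)} There are a polarised cscK threefold $(X,L)$, a line bundle $E$ and a number $\alpha_*>0$ such that $(X,L,E)$ is $\alpha_*$-polystable, while \eqref{eq:KYM} has a solution with $\alpha\geq0$ if and only if $\alpha<\alpha_*$.
\end{main}

In \S\ref{sec:prelim} we reduce \eqref{eq:KYM} to a scalar equation. In \S\ref{sec:analytic} we study its energy and prove the analytic parts of Theorems~\ref{thm:A} and~\ref{thm:B}. The idea of following the HYM metric along approximate geodesics is taken from \cite{AGGPY,PY}, and the passage from a perturbation argument to coercivity follows \cite{BB,BDL}. A finite-dimensional condition like (c) appears in Hong's work on ruled manifolds \cite{Ho}; see also \cite{LS}. In \S\ref{sec:alg} we treat algebraic stability. The main step there is an exact slope formula, proved with Donaldson's method of restriction to divisors \cite{D1,D2}. The examples are in \S\ref{sec:examples}.

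\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and state the known results on K\"ahler potentials that we use. We write $\omega^{[k]}=\omega^k/k!$, $\omega_\phi=\omega+\ddb\phi$ and $dV_\phi=\omega_\phi^{[n]}$. We set $S_\omega=\Lambda_\omega\operatorname{Ric}\omega$, with mean $\hat S$. A real $(1,1)$-form with eigenvalues $\beta_i$ has squared norm $\sum\beta_i^2$.

\subsection{Reduction to stable vector bundles}\label{sec:reduction}

The bundle $E$ has a HYM reduction, for one or equivalently every metric in the class, if and only if it is polystable \cite{D1,UY,RS,AB}. Every condition in Theorems~\ref{thm:A} and~\ref{thm:B} therefore implies polystability, which we assume from now on.

The inner product on $\operatorname{Lie}G$ is a positive combination of finitely many forms $-\tr\rho(x)\rho(y)$, with $\rho$ an irreducible unitary representation. On the simple factors we use the adjoint representations. On the centre we use characters: their squares generate a convex cone which is dense in the cone of semidefinite forms, and so contains its interior.

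The vector bundles associated to these representations are polystable. Let $V_1,\dots,V_l$ be their stable summands and $a_j>0$ the corresponding coefficients. When $G=U(r)$ with the trace form, we simply take the summands of the standard associated bundle and $a_j=1$. Given $\omega$, let $R_j$ be the primitive part of $iF$ for the HYM metric of $V_j$, and put
\[
e(\omega)=\sum_ja_j|R_j|^2_\omega .
\]
Then $|F_H|^2-e(\omega)$ is constant. Since
\begin{equation}\label{eq:KL}
|R_j|^2\,\omega^{[n]}=-\tr R_j^2\wedge\omega^{[n-2]},
\end{equation}
the mean $\hat e=\sum a_j\hat e_j$ of $e(\omega)$ is topological. The system \eqref{eq:KYM} becomes
\begin{equation}\label{eq:scalar}
S_\omega-\hat S=\alpha\,(e(\omega)-\hat e).
\end{equation}

A holomorphic vector field $v$ on $X$ \emph{lifts} to an invariant holomorphic vector field on $E$ if and only if $\iota_vF_H$ is $\dbar$-exact. The adjoint bundle is a holomorphic direct summand of the sum of the endomorphism bundles of the associated bundles. Hence $v$ lifts to $E$ if and only if it lifts to every $V_j$. A $1$-parameter subgroup lifts if its generator does.

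\subsection{The space of K\"ahler potentials}

Let $\cH$ be the space of smooth K\"ahler potentials. The Monge--Amp\`ere energy $I$ and the K-energy $M$ vanish at $0$ and satisfy
\[
dI(\psi)=\int_X\psi\,dV_\phi,\qquad dM(\psi)=-\int_X\psi\,(S_{\omega_\phi}-\hat S)\,dV_\phi .
\]
We identify metrics with potentials normalised by $I=0$. For a path $\phi_t$ put $\kappa=\ddot\phi-|\partial\dot\phi|^2$ and $v=\nabla^{1,0}\dot\phi$, so that $\iota_v\omega_\phi=i\dbar\dot\phi$. Then
\begin{equation}\label{eq:Mhess}
I''=\int_X\kappa\,dV_\phi,\qquad M''=\|\dbar v\|^2-\int_X\kappa\,(S_{\omega_\phi}-\hat S)\,dV_\phi .
\end{equation}
We use the following facts.

\begin{enumerate}
\item[(F1)] Any $\phi_0,\phi_1\in\cH$ are joined by a unique weak geodesic. It has bounded Laplacian and is the $C^1$ limit of smooth paths in $\cH$ with the same ends and with $\kappa>0$. Along it $I$ is affine \cite{Ch}.
\item[(F2)] The K-energy, extended by the Chen--Tian formula, is convex along this geodesic, and $M(\phi_1)-M(\phi_0)\geq dM_{\phi_0}(\dot\phi_0)$ \cite{BB}.
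\item[(F3)] Weak geodesics are minimising, with constant speed, for the distance $d_1(\phi_0,\phi_1)=\int|\dot\phi_0|\,dV_{\phi_0}$. On the completion $\mathcal E^1$ we have $\int|u-w|(dV_u+dV_w)\leq Cd_1(u,w)$, and $d_1$-convergence implies $L^1$ convergence \cite{Da}. The group $\Gamma$ acts isometrically on normalised potentials.
\item[(F4)] A $d_1$-bounded set on which $M$ is bounded above is relatively compact in $\mathcal E^1$. Aubin's functional $I_A(u,w)=\int(u-w)(dV_w-dV_u)$ satisfies the triangle inequality up to a constant factor. For normalised potentials, $I_A(u,u_k)\to0$ implies $d_1(u,u_k)\to0$ \cite{BBEGZ,Da}.
\end{enumerate}

Let $\fk=\fk(\omega)$ be the Lie algebra of Killing potentials with mean zero, and $K\subset\Gamma$ the corresponding compact group. For $h\in\fk$, pulling back $\omega$ by the flow of $\xi_h=\operatorname{Re}\nabla^{1,0}h$ gives a smooth geodesic $\exp(th)$ with initial velocity $h$. If $\fl\subset\fk$ is a subalgebra, $\exp$ is a diffeomorphism from $\fl$ onto the orbit of $\omega$ under the connected group with Lie algebra $\fl^c$. This orbit is a symmetric space of nonpositive curvature. Its $d_1$-bounded subsets are relatively compact in it, because $d_1(\omega,\exp h)=\|h\|_{L^1}$. If $\omega$ is cscK then $\Gamma=K^c$, by the Matsushima--Lichnerowicz theorem, and $M$ is constant on the $\Gamma$-orbit $\exp\fk$.

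We denote by $\fk_E\subset\fk$ the subalgebra of those $h$ for which $\nabla^{1,0}h$ lifts to $E$.

\section{Existence and uniqueness of solutions}\label{sec:analytic}

In this section we prove the equivalence of (a), (b) and (c), together with the first two assertions of Theorem~\ref{thm:B}.

\subsection{The reduced energy}\label{sec:energy}

We first construct a primitive of $e-\hat e$ (cf.\ \cite{AGG,FS,PY}). Let $V$ be one of the $V_j$. For a Hermitian metric $H$ on $V$ put $R_H=iF_H-\mu\,\omega\Id$, where $\mu\in\RR$ is fixed by $\int\tr R_H\wedge\omega^{n-1}=0$. The metric $He^{-\mu\phi}$ is HYM for $\omega_\phi$ if and only if
\begin{equation}\label{eq:HE}
R_H\wedge\omega_\phi^{n-1}=0,
\end{equation}
and then $R_H$ is the form $R_j$ of \S\ref{sec:reduction}. As $V$ is stable, \eqref{eq:HE} has a solution $H_\phi$, unique up to scale. Since $V$ is simple, the implicit function theorem shows that $\phi\mapsto H_\phi$, with the scale fixed, is smooth from $C^{k,\gamma}$ to $C^{k,\gamma}$ near each point of $\cH$, for $k\geq2$.

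For a path $H_t$ from $H_0$ to $H$, with $b=H_t^{-1}\dot H_t$, we have $\dot R=i\dbar\partial_{H_t}b$. The Bott--Chern form $B(H_0,H)=2\int_0^1\tr(bR_{H_t})\,dt$ is independent of the path modulo $\operatorname{Im}\partial+\operatorname{Im}\dbar$, and
\begin{equation}\label{eq:BC}
\ddb B(H_0,H)=\tr R_{H_0}^2-\tr R_H^2 .
\end{equation}
We fix $H_0$ and define
\[
Q(\phi,H)=\int_XB(H_0,H)\wedge\omega_\phi^{[n-1]}-\frac1{(n-1)!}\sum_{k=0}^{n-2}\int_X\phi\,\tr R_{H_0}^2\wedge\omega_\phi^k\wedge\omega^{n-2-k}.
\]
By \eqref{eq:BC}, the derivative of $Q$ with respect to $\phi$ is $-\int\dot\phi\,\tr R_H^2\wedge\omega_\phi^{[n-2]}$. Suppose that $(\phi_\tau,H_\tau)$ depends smoothly on a complex parameter, and let $\boldsymbol\omega$ and $\mathbf R$ be the forms $\omega_\phi$ and $R_H$ computed on the total space. Applying \eqref{eq:BC} there gives
\begin{equation}\label{eq:fibre}
\ddb\,Q(\phi_\tau,H_\tau)=-\int_X\tr\mathbf R^2\wedge\boldsymbol\omega^{[n-1]} .
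\end{equation}
For fixed $\phi$, $Q$ is Donaldson's functional, which is minimised by $H_\phi$ \cite{D1}. For $V=V_j$ we put
\[
P_j(\phi)=\min_HQ(\phi,H)=Q(\phi,H_\phi),\qquad N_j=P_j-\hat e_jI,
\]
and we define $N=\sum a_jN_j$ and $M_\alpha=M+\alpha N$. By \eqref{eq:KL},
\[
dP_j(\psi)=\int_X\psi\,|R_j|^2dV_\phi,\qquad dN(\psi)=\int_X\psi\,(e-\hat e)\,dV_\phi .
\]
Thus the solutions of \eqref{eq:scalar} are the critical points of the \emph{energy} $M_\alpha$. A cscK metric is adapted to $E$ if and only if it is a critical point of $N$ on its $\Gamma$-orbit.

The measure $|R_j|^2dV_\phi$ is positive and has fixed mass. Integrating along line segments, we see that $P_j$, $N_j$ and $N$ are \emph{Lipschitz for the supremum norm}. In particular they extend to uniform limits of smooth potentials.

\begin{proposition}\label{prop:hess}
Let $\Pi$ be the orthogonal projection of $\Omega^{0,1}(\operatorname{End}V_j)$ onto $\ker\dbar^*$. Along a smooth path in $\cH$,
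\begin{equation}\label{eq:hess}
P_j''=\int_X\kappa\,|R_j|^2dV_\phi+2\,\|\Pi(\iota_vR_j)\|^2 .
\end{equation}
Consequently each $N_j$ is convex along weak geodesics, and $N(\phi_1)-N(\phi_0)\geq dN_{\phi_0}(\dot\phi_0)$.
\end{proposition}

\begin{proof}
We apply \eqref{eq:fibre} with $t=\tau+\bar\tau$ and $H_t=H_{\phi_t}$, and write $R=R_j$. The vector $\partial_\tau-v$ is $\boldsymbol\omega$-orthogonal to $X$ and has square $\kappa$. Its contraction with $\mathbf R$ restricts on $X$ to $-\beta$, where $\beta=i\dbar b+\iota_vR$. We expand $\tr\mathbf R^2\wedge\boldsymbol\omega^{[n-1]}$ in this splitting. The purely horizontal component of $\mathbf R$ drops out by \eqref{eq:HE}, and we obtain $P_j''=\int(\kappa|R|^2+2|\beta|^2)\,dV_\phi$.

Differentiating \eqref{eq:HE} in $t$, and using $[F_H,b]\wedge\omega_\phi^{n-1}=0$, we get
\[
\partial_H(i\dbar b)\wedge\omega_\phi^{[n-1]}=R\wedge\ddb\dot\phi\wedge\omega_\phi^{[n-2]} .
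\]
Contracting \eqref{eq:HE} with $v$ and applying $\partial_H$, we get
\[
\partial_H(\iota_vR)\wedge\omega_\phi^{[n-1]}=-R\wedge\ddb\dot\phi\wedge\omega_\phi^{[n-2]} .
\]
Hence $\dbar^*\beta=0$, so $\beta=\Pi(\iota_vR)$. This proves \eqref{eq:hess}.

It follows that $P_j$ is convex along the approximating paths in (F1). Convexity and the tangent inequality at $t=0$ pass to the $C^1$ limit by the Lipschitz property, and $I$ is affine along the limit.
\end{proof}

We record some consequences.

First, for $h\in\fk$ the second derivative of $N$ along $\exp(th)$ vanishes at $t=0$ if and only if $h\in\fk_E$. Indeed, $\iota_vR_j$ differs from $i\,\iota_vF$ by a $\dbar$-exact form. By \eqref{eq:Mhess}, the Hessian of $M_\alpha$ at a critical point is $\|\dbar v\|^2+2\alpha\sum a_j\|\Pi(\iota_vR_j)\|^2$. Modulo constants, its kernel is $\fk$ if $\alpha=0$ and $\fk_E$ if $\alpha>0$.

Second, let $g\in\Gamma$ satisfy $g^*V_j\cong V_j$ for all $j$. Then $g$ preserves $dM$ and $dN$. It therefore changes $M$ and $N$ by constants, which are additive in $g$.

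Finally, let $\nu$ be a smooth volume form with the same mass as $dV_0$, and put $J_\nu(\phi)=\int\phi\,\nu-I(\phi)$. Along smooth geodesics $J_\nu''=\int|\partial\dot\phi|^2\nu$. By (F1), $J_\nu$ satisfies the same convexity and tangent inequality as $M$ and $N$. So for $\alpha,\varepsilon\geq0$, \emph{every critical point of $M_\alpha+\varepsilon J_\nu$ is a global minimum on $\cH$.}

\subsection{Deforming an orbit of solutions}

We need the same deformation argument in two situations.

\begin{proposition}\label{prop:deform}
Let $(\cF_0,\cF_1,\fl)$ be either $(M,N,\fk)$, or $(M_\alpha,J_\nu,\fk_E)$ with $\alpha>0$. Suppose that $\omega$ is a critical point of $\cF_0$ at which $d\cF_1$ vanishes on $\fl$. Then $\cF_0+\varepsilon\cF_1$ has a critical point $\omega_\varepsilon$ for all small $\varepsilon$, and $\omega_\varepsilon\to\omega$ smoothly.
\end{proposition}

\begin{proof}
In this proof all functions are normalised to have mean zero for $dV_0$. Write $d\cF_i(\psi)=\int\psi\,\cG_i(\phi)\,dV_0$. The maps $\cG_i$ are smooth from a neighbourhood of $0$ in $C^{4,\gamma}$ to $C^{0,\gamma}$. The linearisation of $\cG_0$ at $0$ is symmetric, has kernel $\fl$, and is a compact perturbation of the Lichnerowicz operator. It is therefore an isomorphism between the $L^2$-orthogonal complements of $\fl$.

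For small $x\in\fl$ and $\varepsilon$, the implicit function theorem gives a unique small $y(x,\varepsilon)\in\fl^\perp$ with
\[
(\cG_0+\varepsilon\cG_1)(x+y(x,\varepsilon))\in\fl .
\]
The manifold $\exp\fl$ consists of critical points of $\cF_0$ and is tangent to $\fl$. By uniqueness it is parametrised near $\omega$ by $x+y(x,0)$. Hence
\[
(\cF_0+\varepsilon\cF_1)(x+y(x,\varepsilon))=\cF_0(0)+\varepsilon f(x,\varepsilon),
\]
where $f$ is smooth and $f(\cdot,0)$ is the restriction of $\cF_1$ to $\exp\fl$.

By hypothesis $0$ is a critical point of $f(\cdot,0)$. Computing along geodesics, we find that its Hessian is semipositive, with kernel $\fl_0=\fk_E$ in the first case and $\fl_0=0$ in the second. Let $\fl_1$ be the orthogonal complement of $\fl_0$ in $\fl$. Then $f(\cdot,\varepsilon)|_{\fl_1}$ has a critical point $x_\varepsilon$ tending to $0$. At $\phi=x_\varepsilon+y(x_\varepsilon,\varepsilon)$, the gradient $h=(\cG_0+\varepsilon\cG_1)(\phi)$ lies in $\fl_0$.

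It remains to show that $h=0$ in the first case. The flow of $\xi_h$ lifts to $E$, so it changes $M+\varepsilon N$ at a rate which does not depend on the metric. At $\omega$ this rate is $\varepsilon\,dN(h)=0$. At $\omega_\phi$ the flow has velocity $h+\xi_h\phi$, and so
\[
0=\int_X(h+\xi_h\phi)\,h\,dV_0\geq(1-C\|\phi\|_{C^1})\,\|h\|^2_{L^2}.
\]
Thus $h=0$ for small $\varepsilon$.

If $\phi\in C^{k,\gamma}$ with $k\geq4$, then $H_\phi\in C^{k,\gamma}$, and the equation gives $S_{\omega_\phi}\in C^{k-2,\gamma}$. Schauder theory gives $\log(\omega_\phi^n/\omega^n)\in C^{k,\gamma}$ and then $\phi\in C^{k+2,\gamma}$, with bounds independent of $\varepsilon$.
\end{proof}

The first case proves (c)$\Rightarrow$(b) and the last assertion of Theorem~\ref{thm:A}. The implication (b)$\Rightarrow$(a) is trivial.

\subsection{Uniqueness and coercivity}

Let $\omega$ solve \eqref{eq:scalar} with $\alpha>0$, and add a constant so that $M_\alpha(\omega)=0$. Then $M_\alpha\geq0$. Let $\Gamma_E\subset\Gamma$ be the connected group with Lie algebra $\fk_E^c$, and let $Z=\exp\fk_E$ be the orbit of $\omega$. The elements of $\Gamma_E$ lift to $E$ and preserve $M_\alpha$, and all points of $Z$ are solutions.

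\begin{lemma}\label{lem:rigid}
Let $u_k$ be normalised potentials, each with bounded Laplacian. If $u_k\to u$ in $\mathcal E^1$ and $\limsup M_\alpha(u_k)\leq0$, then $u\in Z$.
\end{lemma}

\begin{proof}
We may suppose that $u_k\in\cH$. To see this, approximate the density of $dV_{u_k}$ in $L^1$ by uniformly bounded, smooth, positive densities. By the stability theorem of \cite{Ko}, the potentials given by Yau's theorem converge uniformly to $u_k$. Hence both $M$ and $N$ converge.

Fix a volume form $\nu$. The function $J_{dV_0}$ is proper on $Z$, being strictly convex with a critical point at $\omega$. Since $J_\nu-J_{dV_0}$ is bounded, $J_\nu$ attains its minimum on $Z$. We apply Proposition~\ref{prop:deform} at that point. For small $\varepsilon>0$ the resulting metric $\omega_\varepsilon$ minimises $M_\alpha+\varepsilon J_\nu$, so
\[
M_\alpha(u_k)+\varepsilon J_\nu(u_k)\geq M_\alpha(\omega_\varepsilon)+\varepsilon J_\nu(\omega_\varepsilon)\geq\varepsilon J_\nu(\omega_\varepsilon).
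\]
Letting $k\to\infty$, dividing by $\varepsilon$ and letting $\varepsilon\to0$, we obtain $J_\nu(u)\geq\min_ZJ_\nu$ for every $\nu$.

We now take $\nu=dV_{u_k}$, and let $w_k\in Z$ be the minimum point. For this $\nu$, Aubin's inequalities say that $J_\nu(w)-J_\nu(u_k)$ lies between $I_A(u_k,w)/(n+1)$ and $I_A(u_k,w)$ for all $w\in\mathcal E^1$. Therefore
\[
I_A(u_k,w_k)\leq(n+1)\,I_A(u_k,u)\leq Cd_1(u_k,u)\longrightarrow0 .
\]
By (F4), $w_k\to u$. As $Z$ is closed in $\mathcal E^1$, we conclude that $u\in Z$.
\end{proof}

\begin{theorem}\label{thm:coercive}
The set of solutions of \eqref{eq:scalar} is $Z$. There is $\delta>0$ such that
\[
M_\alpha(\phi)\geq\delta\,\big(d_1(\phi,Z)-1\big)\qquad\text{for all normalised }\phi\in\cH .
\]
\end{theorem}

\begin{proof}
Any solution minimises $M_\alpha$, so it lies in $Z$ by Lemma~\ref{lem:rigid} applied to a constant sequence.

If the inequality fails for every $\delta$, there are $\phi_k$ with $T_k=d_1(\phi_k,Z)>1$ and $M_\alpha(\phi_k)/T_k\to0$. Acting by $\Gamma_E$, we may suppose that $\omega$ is a nearest point of $Z$ to $\phi_k$. Let $u_k$ be the point at distance $1$ from $\omega$ on the weak geodesic to $\phi_k$. Then $d_1(u_k,Z)=1$, and $M_\alpha(u_k)\leq M_\alpha(\phi_k)/T_k$ by convexity. The tangent inequality along this geodesic gives $N(u_k)\geq N(\omega)-\sup|e(\omega)-\hat e|$. Hence $M(u_k)$ is bounded above, and by (F4) a subsequence converges to some $u$ with $d_1(u,Z)=1$. This contradicts Lemma~\ref{lem:rigid}.
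\end{proof}

Two HYM reductions for the same metric differ by a holomorphic gauge transformation. So we have proved the first two assertions of Theorem~\ref{thm:B}.

\begin{proof}[Proof of \textup{(a)$\Rightarrow$(c)}]
Let $O$ be the $\Gamma$-orbit of a cscK metric. By Theorem~\ref{thm:coercive}, a minimising sequence for $M_\alpha$ on $O$ stays at bounded distance from $Z$. After acting by $\Gamma_E$ it is $d_1$-bounded, so a subsequence converges in $O$. Since $M$ is constant on $O$ and $\alpha>0$, the limit minimises $N$ on $O$. It is therefore adapted to $E$.
\end{proof}

\section{Algebraic stability}\label{sec:alg}

In this section the K\"ahler class is $2\pi c_1(L)$, and $\Gamma$ is a linear algebraic group. We define the weight $W$, identify it with a slope of $N$, and finish the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection{Weights of test configurations}\label{sec:weights}

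Test configurations $(\cX,\cL)$ for $(X,L)$ are taken to be normal, with $\cL$ a relatively ample $\mathbb Q$-line bundle. They are compactified over $\PP^1$, so that $\cX\setminus\cX_0=X\times(\PP^1\setminus0)$. We normalise the Donaldson--Futaki invariant as
\[
\DF(\cX,\cL)=\frac{K_{\cX/\PP^1}\cdot\cL^n}{n!}+\hat S\,\frac{\cL^{n+1}}{(n+1)!}.
\]
A \emph{model} of $V_j$ is a vector bundle $\cV$ extending the pull-back of $V_j$, on a smooth projective variety $Y$ with a morphism $Y\to\cX$ which is an isomorphism off $\cX_0$. Models exist, since $Y$ can be taken to dominate $X\times\PP^1$. Let $\mu_j$ be the constant $\mu$ of \S\ref{sec:energy} for $V_j$; both $\mu_j$ and $\hat e_j$ are now rational. We define
\begin{equation}\label{eq:W}
W_j(\cX,\cL)=\inf_{\cV}\ \frac{-2\operatorname{ch}_2(\cV\otimes\cL^{-\mu_j})\cdot\cL^{n-1}}{(n-1)!}-\hat e_j\,\frac{\cL^{n+1}}{(n+1)!},\qquad W=\sum_ja_jW_j .
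\end{equation}

A $1$-parameter subgroup $\lambda$ of $\Gamma$ defines a product configuration $\cX_\lambda$, by gluing $X\times(\PP^1\setminus0)$ to $X\times\CC$ along $(x,\tau)\mapsto(\lambda(\tau)x,\tau)$. Its polarisation is determined up to multiples of the fibre, which do not affect \eqref{eq:W}. We write $W_j(\lambda)$ and $W(\lambda)$ for its weights. Two subgroups are \emph{equivalent} if they define isomorphic test configurations. This means that $\lambda'=p\lambda p^{-1}$, where $p$ lies in the group $\Gamma(\lambda)$ of elements for which $\lim_{\tau\to0}\lambda(\tau)p\lambda(\tau)^{-1}$ exists.

\begin{definition}\label{def:stab}
The triple $(X,L,E)$ is \emph{$\alpha$-polystable} if $E$ is polystable and $\DF+\alpha W\geq0$ for every test configuration, with equality only if $\cX\cong\cX_\lambda$ for a subgroup $\lambda$, possibly trivial, which lifts to $E$.
\end{definition}

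Choose a smooth $S^1$-invariant metric on $\cL$ whose curvature is positive on all fibres and semipositive over the unit disc. It defines potentials $\phi_t\in\cH$, where $t=-\log|\tau|^2$. By \cite{BHJ},
\begin{equation}\label{eq:BHJ}
\lim_{t\to\infty}\frac{I(\phi_t)}t=(2\pi)^n\frac{\cL^{n+1}}{(n+1)!},\qquad\lim_{t\to\infty}\frac{M(\phi_t)}t\leq(2\pi)^n\DF,
\end{equation}
with equality in the second formula if and only if $\cX_0$ is reduced.

Let $\cV$ be a model with a smooth Hermitian metric, restricting to $H_\tau$ on the fibres. Put $f(\tau)=Q(\phi_t,H_\tau e^{\mu_j\phi_t})$. By \eqref{eq:fibre}, on $\PP^1\setminus0$ the form $\ddb f$ is the fibre integral of a smooth Chern--Weil form on $Y$. By Stokes' theorem, the mean $\bar f(t)$ of $f$ over the circle $|\tau|^2=e^{-t}$ satisfies
\begin{equation}\label{eq:slopef}
\lim_{t\to\infty}\frac{\bar f(t)}t=(2\pi)^n\,\frac{-2\operatorname{ch}_2(\cV\otimes\cL^{-\mu_j})\cdot\cL^{n-1}}{(n-1)!}.
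\end{equation}
Since $P_j(\phi_t)\leq f(\tau)$, we conclude that
\begin{equation}\label{eq:upper}
\limsup_{t\to\infty}N_j(\phi_t)/t\leq(2\pi)^nW_j(\cX,\cL).
\end{equation}
The left-hand side is finite, because $N_j$ is Lipschitz and $\sup|\phi_t|=O(t)$. The numbers in \eqref{eq:W} have a common denominator independent of the model. Hence the infimum is attained and \emph{$W_j$ is rational}.

\subsection{Existence implies polystability}

\begin{proof}[End of the proof of Theorem~\ref{thm:B}]
We take the solution $\omega$ as base point. Since $M_\alpha\geq0$, formulae \eqref{eq:BHJ} and \eqref{eq:upper} give $\DF+\alpha W\geq0$. Suppose that equality holds. Then $\cX_0$ is reduced and $M_\alpha(\phi_t)=o(t)$. We argue as in \cite{Be,BDL}.

By \cite{PS,Be} there is a weak geodesic ray $\rho_t$ with $\rho_0=0$ and $|\rho_t-\phi_t|\leq C$. Let $u^T_t$, $0\leq t\leq T$, be the weak geodesic from $0$ to $\phi_T$. The comparison principle gives $|u_t^T-\rho_t|\leq Ct/T$, and convexity gives $M_\alpha(u^T_t)\leq(t/T)M_\alpha(\phi_T)$. Letting $T\to\infty$ and applying Lemma~\ref{lem:rigid}, we find that each $\rho_t$ lies in $Z$ after normalisation. By uniqueness of weak geodesics, $\rho_t=\exp(th)+at$ for some $h\in\fk_E$ and $a\in\RR$.

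Replacing $L$ by a power, we suppose that $\cL$ is a line bundle. The flow of $\xi_h$ has a lift to $L$ which pulls back the metric $|\cdot|^2$ of curvature $\omega$ to $|\cdot|^2e^{-\rho_t}$. It acts on $H^0(X,L^k)$ diagonally with real weights. If $s$ is an eigenvector, then $\sup_X|s|^2e^{-k\rho_t}$ is a constant multiple of $e^{-wt}$, where $w$ is its weight.

On the other hand, $\cX$ is normal and $\cX_0$ is reduced. So any nonzero $s\in H^0(X,L^k)$ extends as $\tau^{m(s)}\tilde s$, where $m(s)\in\ZZ$ and $\tilde s$ is a section of $\cL^k$ which is regular along $\cX_0$ and not identically zero on it. Then $\sup_X|s|^2e^{-k\rho_t}$ is comparable to $e^{-m(s)t}$. Thus the weights are integers, and the flow is $\lambda(e^{-t/2})$ for a $1$-parameter subgroup $\lambda$, which lifts to $E$. Moreover $\cX$ and $\cX_\lambda$ define the same function $m$, that is, the same filtration of the section ring. Hence they are isomorphic.
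\end{proof}

\subsection{The slope along a $1$-parameter subgroup}

We now show that \eqref{eq:upper} is an equality for product configurations. In the chart $X\times\CC$ of $\cX_\lambda$, the bundle $V_j$ becomes the family $\lambda(\tau)_*V_j$, $\tau\neq0$. By Langton's theorem \cite{Lt}, this family extends to a coherent sheaf $\cV$, flat over $\CC$, whose central fibre $\cV_0$ is torsion-free and slope semistable.

\begin{proposition}\label{prop:slope}
For any metric $\omega\in2\pi c_1(L)$,
\[
\lim_{t\to\infty}N_j\big(\lambda(e^{-t/2})^*\omega\big)/t=(2\pi)^nW_j(\lambda).
\]
Moreover, $W_j(\lambda)$ is the value of the expression in \eqref{eq:W} on the sheaf $\cV$.
\end{proposition}

\begin{proof}
By the Lipschitz property we may take $\omega$ invariant under $\lambda(S^1)$. We choose the metric on $\cL$ to be constant in $\tau$ in the chart $X\times\CC$, for $|\tau|\leq1$.

The sheaf $\cV$ is locally free off $\Sigma\times0$, where $\Sigma\subset X$ has codimension at least $2$. Choose a resolution $Y\to\cX_\lambda$, an isomorphism off $\Sigma\times0$, on which the pull-back of $\cV$ modulo torsion is locally free. This is a model. It gives the same number as $\cV$ in \eqref{eq:W}, because $\Sigma\times0$ has codimension at least $3$. Fix a smooth metric on it, with restrictions $H_\tau$ to the stable bundles $\cV_\tau$, $\tau\neq0$. Then $P_j(\phi_t)=f(\tau)+b_X(\tau)/(n-1)!$, where
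\[
b_X(\tau)=\min_H\int_XB(H_\tau,H)\wedge\omega^{n-1}\leq0
\]
and $H$ runs over the metrics on $\cV_\tau$. In view of \eqref{eq:slopef} and \eqref{eq:upper}, it suffices to prove that \emph{the circle means of $b_X$ are $o(t)$}. We prove this by induction on $n\geq1$, for any flat family of stable bundles with torsion-free semistable central fibre and any such resolution.

Let $n=1$, so that $\cV$ is locally free. By \cite{Fa} there is a vector bundle $U$ with $H^0(\cV_0\otimes U)=H^1(\cV_0\otimes U)=0$. The same then holds for small $\tau$. By Riemann--Roch and a conformal change, $U$ has a metric with $i\tr F_U/\operatorname{rk}U+\frac12\operatorname{Ric}\omega=-\mu\,\omega$. Let $\Delta_H$ be the Dolbeault Laplacian on $\cV_\tau\otimes U$. The anomaly formula for its regularised determinant \cite{Qu,BGS,D2} reads
\[
\int_XB(H_\tau,H)=C_0\,\big(\log\det\Delta_{H_\tau}-\log\det\Delta_H\big),
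\]
where $C_0>0$ depends only on $\operatorname{rk}U$. The first determinant is continuous and nonzero at $\tau=0$. When $H$ is HYM the second is bounded above, since HYM connections over a curve form a compact set modulo gauge. Hence $b_X$ is bounded.

Let $n\geq2$. Take $m$ large and a general section $s\in H^0(X,L^m)$ with $|s|\leq1$ and divisor $D$. Then $\cV_0|_D$ is torsion-free and semistable, by Flenner's theorem \cite[\S7.1]{HL}. A stable bundle remains stable on every smooth divisor whose degree exceeds a bound depending only on its Chern numbers \cite[Theorem~5.2]{Lg}. So $\cV_\tau|_D$ is stable for all $\tau\neq0$. By Bertini's theorem, the preimage $Y_D$ of $D\times\CC$ is smooth and has no component over $\tau=0$. The inductive hypothesis therefore applies to $b_D$.

Let $H$ be the HYM metric of $\cV_\tau$. The Poincar\'e--Lelong formula $\ddb\log|s|^2=2\pi[D]-m\omega$ and \eqref{eq:BC} give
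\[
m\,b_X(\tau)=2\pi\int_DB(H_\tau,H)\wedge\omega^{n-2}+\int_X\log|s|^2\,\big(\tr R_H^2-\tr R_{H_\tau}^2\big)\wedge\omega^{n-2}.
\]
The term containing $R_H$ is nonnegative by \eqref{eq:KL}. The form $\tr R_{H_\tau}^2\wedge\omega^{n-2}$ is the restriction of a smooth form on $Y$. So, for a K\"ahler form $\eta$ on $Y$,
\[
m\,b_X(\tau)\geq2\pi\,b_D(\tau)+C\,u(\tau),\qquad u(\tau)=\int_{Y_\tau}\log|s|^2\,\eta^n .
\]
The measure $\ddb u$ is the direct image of $(2\pi[Y_D]-m\omega)\wedge\eta^n$. It has no atom at $0$, since $Y_D$ has no component there. By Jensen's formula the circle means of $u$ are $o(t)$, which completes the induction.
\end{proof}

\subsection{The numerical criterion}

To pass from $1$-parameter subgroups to irrational directions we use an argument of Thurston \cite{Th}.

\begin{lemma}\label{lem:PL}
A sublinear function $\sigma\colon\RR^k\to\RR$ which takes integer values on $\ZZ^k$ is the maximum of finitely many integral linear forms.
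\end{lemma}

\begin{proof}
Let $e_1,\dots,e_k$ be a basis of $\ZZ^k$, and put $\sigma_1(x)=\lim_{m\to\infty}(\sigma(me_1+x)-m\sigma(e_1))$. This function is sublinear, integral on $\ZZ^k$ and at most $\sigma$. It satisfies $\sigma_1(x+te_1)=\sigma_1(x)+t\sigma(e_1)$. Repeating the construction with $e_2,\dots,e_k$, we obtain an integral linear form $\ell\leq\sigma$ with $\ell(e_1)=\sigma(e_1)$. Only finitely many integral forms are bounded by $\sigma$. Their maximum equals $\sigma$ on every primitive vector, and hence everywhere.
\end{proof}

\begin{proof}[Proof of \textup{(c)$\Leftrightarrow$(d)}]
Suppose that $\omega$ is adapted to $E$, and let $\lambda$ be given. Since $\Gamma=K\cdot\Gamma(\lambda)$, we may replace $\lambda$ by an equivalent subgroup with $\lambda(S^1)\subset K$. Then $\lambda(e^{-t/2})^*\omega=\exp(th)$ for some $h\in\fk$. Along this geodesic $N$ is convex, with derivative zero at $t=0$. By Proposition~\ref{prop:slope}, $W(\lambda)\geq0$. If $W(\lambda)=0$ then $N$ is constant on the ray, so $h\in\fk_E$. This proves (d).

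Conversely, assume (d). The group $A=\{g\in\Gamma:g^*V_j\cong V_j\text{ for all }j\}$ is Zariski closed. This follows from semicontinuity, since a nonzero map between stable bundles of equal slope is an isomorphism. Let $T_A$ be a maximal torus of $A$. Choose a cscK metric $\omega$ invariant under the compact form of $T_A$, whose Lie algebra we denote by $\ft_A\subset\fk$. For $h\in\fk$ put
\[
\sigma_j(h)=\lim_{t\to\infty}N_j(\exp th)/t,\qquad\sigma=\sum a_j\sigma_j .
\]

Let $\ft\subset\fk$ be a maximal abelian subalgebra containing $\ft_A$. We claim that $\sigma>0$ on $\ft\setminus\ft_A$. The function $N_j\circ\exp$ is convex and Lipschitz on $\ft$, so $\sigma_j$ is sublinear. On the lattice of $1$-parameter subgroups it equals $(2\pi)^nW_j(\lambda)$, and the numbers $W_j(\lambda)$ have a denominator independent of $\lambda$. By Lemma~\ref{lem:PL}, $\ft$ is a finite union of rational polyhedral cones on each of which $\sigma$ is linear. Hence (d) gives $\sigma\geq0$ on $\ft$, and the zero set $\ft^0$ of $\sigma$ is a finite union of rational cones.

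Again by (d), a lattice point of $\ft^0$ generates a subgroup which is conjugate into $A$, and hence into $T_A$. So $\ft^0$ is contained in the union of the finitely many Weyl translates of $\ft_A$. On the other hand, $T_A$ changes $N$ by a character, so $\sigma(h+h')=\sigma(h)+\sigma(h')$ for $h\in\ft$ and $h'\in\ft_A$. As $\sigma\geq0$, this forces $\sigma=0$ on $\ft_A$. Thus $N$ is $T_A$-invariant and the cone $\ft^0$ is invariant under translation by $\ft_A$. Comparing dimensions gives $\ft^0=\ft_A$, as claimed.

Let $\mathfrak c$ be the centraliser of $\ft_A$ in $\fk$, and let $\mathfrak c'$ be a complement of $\ft_A$ in $\mathfrak c$. By the claim, $\sigma>0$ on $\mathfrak c'\setminus0$. The set $\{h\in\mathfrak c':N(\exp h)\leq N(\omega)\}$ is closed, star-shaped and contains no ray, so it is compact. Therefore $N$ attains its minimum on $\exp\mathfrak c$, at a cscK metric $\omega'$. The restriction of $dN$ to $\fk(\omega')$ is invariant under the compact form of $T_A$, and it vanishes on the invariant vectors. By averaging, it vanishes identically. So $\omega'$ is adapted to $E$.
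\end{proof}

This completes the proof of Theorem~\ref{thm:A}.

\begin{proof}[Proof of Corollary~\ref{cor:HK}]
On a cscK manifold $\DF(\cX_\lambda)=0$. Hence $\alpha$-polystability for any one $\alpha>0$ implies (d), and so (b). The converse is Theorem~\ref{thm:B}.
\end{proof}

\subsection{The original conjecture}

We now explain why Definition~\ref{def:stab} differs from the notion in \cite[\S4.1]{GF}. There $E$ is a vector bundle of degree zero, and a test configuration includes a flat equivariant sheaf $\mathcal E$ with central fibre $E_0$. The weight of $\det H^*(E_0\otimes\cL^j)$, divided by $j\chi(E_0\otimes\cL^j)$, is expanded as $\sum F_i(E_0)j^{-i}$. The triple is called $\alpha$-K-semistable if
\[
F_{k\alpha}=-F_1(\mathcal O_{\cX_0})-k\alpha\big(F_2(E_0)-F_2(\mathcal O_{\cX_0})\big)\geq0
\]
for all $k$ and all test configurations for $(X,L^k,E)$. The conjecture of \cite{GF} asserts that a solution implies the corresponding polystability.

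\begin{proposition}\label{prop:false}
If $n\geq2$ and $\alpha>0$, no such triple is $\alpha$-K-semistable. In particular, the conjecture fails for the trivial bundle over any polarised cscK surface.
\end{proposition}

\begin{proof}
Blow up a point of $X\times0$ in $X\times\CC$, with exceptional divisor $\Xi$. Take $\cL=L^k(-\Xi)$ with $k$ large, and $\mathcal E=E(m\Xi)$. The sections of $\mathcal E\otimes\cL^j$ are the sections of $E\otimes L^{kj}$ vanishing to order $j-m$ at the point. For large $j$ the weight is their codimension $\operatorname{rk}E\cdot\binom{j-m+n}{n+1}$, up to a sign fixed by convention. Hence
\[
\sum_iF_i(E_0)j^{-i}=\pm\frac{n!}{k^nL^n}\,j^{-n-1}\binom{j-m+n}{n+1}\big(1+O((kj)^{-1})\big).
\]
The same formula with $m=0$ holds for $\mathcal O_{\cX_0}$. Comparing coefficients,
\[
F_{k\alpha}=\mp\frac{\alpha\,n\,m(m-n)}{2L^n}\,k^{1-n}+O(k^{-n}).
\]
The leading terms for $m=1$ and $m=-1$ have opposite signs.
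\end{proof}

\section{Examples}\label{sec:examples}

In this section we make Theorem~\ref{thm:A} explicit on projective space and prove Theorem~\ref{thm:C}.

\subsection{Stable bundles over projective space}

Let $V$ be a stable bundle of rank $2$ over $\PP^n$ with $c_1=0$ and $c_2=d$. By the Grauert--M\"ulich theorem \cite[Chapter~3]{HL}, $V$ is trivial on a general line. The determinant of the cohomology of $V(-1)$ along lines therefore defines a nonzero section $\theta$ of $\mathcal O(d)$ on the Grassmannian. Its zeros are the jumping lines.

\begin{proposition}\label{prop:jump}
The equations \eqref{eq:KYM} on $(\PP^n,\mathcal O(1),V)$ have a solution for some $\alpha>0$, or equivalently for all small $\alpha>0$, if and only if the $SL(n+1,\CC)$-orbit of $\theta$ is closed.
\end{proposition}

\begin{proof}
By homogeneity it suffices to test (d) on subgroups $\lambda$ of $SL(n+1,\CC)$. Then $\cX_\lambda$ is a projective bundle with $\cL^{n+1}=0$. Let $\cV$ be a Langton extension and $f$ the class of a fibre. The class $c_1(\cV)$ is a multiple of $f$, and $c_2(\cV)=d\cL^2+k\cL f$ for some $k\in\ZZ$. By Proposition~\ref{prop:slope}, $W(\lambda)$ is a fixed positive multiple of $k$.

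In the relative Grassmannian of $\cX_\lambda$, the lines meeting the singular set of $\cV$ have codimension at least $2$. Away from them, Grothendieck--Riemann--Roch shows that the jumping divisor of $\cV$ has class $d\varpi+kf$, where $\varpi$ is the Pl\"ucker class. This divisor does not contain the central fibre, by the Grauert--M\"ulich theorem for $\cV_0$. So $\tau^k\lambda(\tau)\theta$ has a nonzero limit as $\tau\to0$. In other words, $k$ is the Hilbert--Mumford weight of $\theta$.

The orbit of $\theta$ is closed if and only if $k\geq0$ for all $\lambda$, with equality only if $\lambda$ is equivalent to a subgroup fixing $\theta$. If $\lambda$ lifts to $V$ and $k=0$, then $\lambda$ fixes $\theta$. Conversely, if $\lambda$ fixes $\theta$ then $W(\lambda)=W(\lambda^{-1})=0$. The convex function $N$ is then constant along a geodesic generated by $\lambda$, so $\lambda$ lifts. Thus closedness is equivalent to (d).
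\end{proof}

On $\PP^2$ with $d=2$ the jumping curve is a smooth conic \cite{Ba}, so every stable bundle has solutions at weak coupling. A stable bundle with $d=3$ whose jumping curve is an irreducible singular cubic has no solution for any $\alpha>0$.

\subsection{Surfaces with a negative curve}

\begin{proof}[Proof of Theorem~\ref{thm:C}\,\textup{(i)}]
Let $(X,L)$ be any polarised surface containing a smooth curve $C$ with $C^2<0$, such as a line on the Fermat quintic. Put $d=L^2$, $\ell=L\cdot C$ and $\delta=\ell^2-dC^2>0$. The class $\theta=dC-\ell L$ satisfies
\[
\theta\cdot L=0,\qquad\theta\cdot C=-\delta,\qquad\theta^2=-d\delta .
\]
The line bundle $V=\mathcal O(k\theta)$ is stable, with $\mu=0$ and $\hat e=2k^2\delta$.

Let $\cX$ be the blow-up of $X\times\PP^1$ along $C\times0$, with exceptional divisor $\Xi$, and let $\cL=L-\varepsilon\Xi$. We use the model $\mathcal O(k\theta+k\beta\Xi)$, where $k\beta\in\ZZ$. Since $\Xi^3=-C^2$, and $\Xi^2\cdot D=-C\cdot D$ for divisors $D$ on $X$, we get
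\begin{align*}
k^{-2}W&\leq-(\theta+\beta\Xi)^2\cdot\cL-\tfrac13\delta\,\cL^3\\
&=2\beta\varepsilon\delta+\beta^2(\ell-\varepsilon C^2)+\delta\varepsilon^2\big(\ell-\tfrac13\varepsilon C^2\big).
\end{align*}
For $\beta=-\varepsilon\delta/\ell$ the right-hand side is $\varepsilon^2\delta\,d\,C^2/\ell+O(\varepsilon^3)$. We fix a small rational $\varepsilon>0$ for which it is negative. The invariant $\DF$ does not depend on $k$. So, given $\alpha>0$, we have $\DF+\alpha W<0$ for large and divisible $k$. By Theorem~\ref{thm:B} there is no solution.
\end{proof}

\subsection{A ruled threefold with an irrational threshold}

We use the Calabi ansatz, as in \cite{KT}. The role of irrationality is modelled on the examples of \cite{ACGT}. For cscK metrics themselves, K-polystability is now known not to imply existence \cite{Liu}. In the following example the base is cscK, and the failure is caused by the coupling.

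\begin{proof}[Proof of Theorem~\ref{thm:C}\,\textup{(ii)}]
Let $X=\PP(\mathcal O\oplus\mathcal O(1,-1))$ over $\PP^1\times\PP^1$, and let $E$ be the pull-back of $\mathcal O(1,-1)$. Let $\omega_1,\omega_2$ be the Fubini--Study forms of area $2\pi$. Let $y$ be the logarithm of the squared fibre norm, with sign chosen so that $\ddb y=\omega_1-\omega_2$. Consider the metrics
\[
\omega=(5+x)\,\omega_1+(5-x)\,\omega_2+\Theta(x)\,i\partial y\wedge\dbar y,\qquad dx/dy=\Theta(x).
\]
Here $\Theta$ is smooth on $[-4,4]$ and positive in the interior, with $\Theta(\pm4)=0$ and $\Theta'(\pm4)=\mp1$. These are exactly the K\"ahler metrics in a certain class $2\pi c_1(L)$ which are invariant under $SU(2)\times SU(2)\times U(1)$. With $p=25-x^2$, their scalar curvature is $(20-(p\Theta)'')/p$.

Put $q=9/p$. As $q(\pm4)=1$, the form
\[
R=q\,(\omega_1-\omega_2)+q'\Theta\,i\partial y\wedge\dbar y
\]
equals $\omega_1-\omega_2+\ddb g(x)$, where $g'=(q-1)/\Theta$ is smooth. Its trace is $(pq)'/p=0$. So $R$ is the HYM curvature of $E$. Its eigenvalues are $q/(5+x)$, $-q/(5-x)$ and $q'$, which gives $p\,|R|^2=(81/p)''$. Equation \eqref{eq:scalar} becomes
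\[
(p\Theta+81\alpha/p)''=20-cp .
\]
Put $u=16-x^2$, so that $81/p=9-u+u^2/p$ and $(u^2)''=236-12p$. The unique solution satisfying the boundary conditions is
\[
p\Theta=\frac{9u}8+\frac{89u^2}{944}-\alpha u^2\Big(\frac1{118}+\frac1p\Big).
\]
It is positive in the interior if and only if
\[
\alpha<\Phi(u)=\frac{(1062+89u)(9+u)}{8u(127+u)}\qquad\text{for all }0<u\leq16 .
\]
The derivative $\Phi'$ has the sign of $80u^2-162u-10287$. So $\Phi$ has its minimum at $u_*=(81+63\sqrt{209})/80<16$, with value
\[
\alpha_*=\frac{178u_*+1863}{8(2u_*+127)}=3.351\ldots
\]
This number is irrational. We have found solutions for $0\leq\alpha<\alpha_*$, including a cscK metric at $\alpha=0$.

Suppose that there is a solution for some $\alpha\geq\alpha_*$. By Theorem~\ref{thm:coercive}, the solutions form a simply connected symmetric space of nonpositive curvature. The compact group $SU(2)\times SU(2)\times U(1)$ acts on it by isometries and has a fixed point, by Cartan's theorem. This contradicts the computation above.

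Finally, consider any test configuration. By Theorem~\ref{thm:B}, $\DF+\alpha W\geq0$ for $0<\alpha<\alpha_*$, and hence for $\alpha=\alpha_*$. Suppose that $\DF+\alpha_*W=0$. Since $\DF$ and $W$ are rational, both vanish. Then $\DF+\alpha W=0$ for $\alpha<\alpha_*$ as well, and Theorem~\ref{thm:B} shows that the configuration is a product induced by a subgroup which lifts. So $(X,L,E)$ is $\alpha_*$-polystable.
\end{proof}

\section{Conclusions and open questions}

Over a cscK manifold we have determined which bundles admit solutions of the coupled equations for some positive coupling. We have proved a Hitchin--Kobayashi correspondence at weak coupling and shown that it fails for general $\alpha$.

We have not determined the exact set of admissible $\alpha$ in general. Theorem~\ref{thm:coercive} shows that coercivity of $M_\alpha$ modulo automorphisms is necessary. Whether it is sufficient, and whether the admissible set is always an interval, depend on a priori estimates which we do not prove here.

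\begin{thebibliography}{AGGPY}
\small
\bibitem[AGG]{AGG} L. \'Alvarez-C\'onsul, M. Garcia-Fernandez, O. Garc\'ia-Prada, \emph{Coupled equations for K\"ahler metrics and Yang--Mills connections}, Geom. Topol. 17 (2013).
\bibitem[AGGPY]{AGGPY} L. \'Alvarez-C\'onsul, M. Garcia-Fernandez, O. Garc\'ia-Prada, V. P. Pingali, C. Yao, \emph{Gravitating vortices and symplectic reduction by stages}, preprint (2024).
\bibitem[AB]{AB} B. Anchouche, I. Biswas, \emph{Einstein--Hermitian connections on polystable principal bundles over a compact K\"ahler manifold}, Amer. J. Math. 123 (2001).
\bibitem[ACGT]{ACGT} V. Apostolov, D. Calderbank, P. Gauduchon, C. T{\o}nnesen-Friedman, \emph{Hamiltonian 2-forms in K\"ahler geometry III}, Invent. Math. 173 (2008).
\bibitem[Ba]{Ba} W. Barth, \emph{Moduli of vector bundles on the projective plane}, Invent. Math. 42 (1977).
\bibitem[Be]{Be} R. Berman, \emph{K-polystability of $\mathbb Q$-Fano varieties admitting K\"ahler--Einstein metrics}, Invent. Math. 203 (2016).
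\bibitem[BB]{BB} R. Berman, B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem[BDL]{BDL} R. Berman, T. Darvas, C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[BGS]{BGS} J.-M. Bismut, H. Gillet, C. Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles I--III}, Comm. Math. Phys. 115 (1988).
\bibitem[BHJ]{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. 21 (2019).
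\bibitem[Ch]{Ch} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).
\bibitem[Da]{Da} T. Darvas, \emph{The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015).
\bibitem[D1]{D1} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).
\bibitem[D2]{D2} S. K. Donaldson, \emph{Infinite determinants, stable bundles and curvature}, Duke Math. J. 54 (1987).
\bibitem[Fa]{Fa} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).
\bibitem[FS]{FS} A. Futaki, J. Shi, \emph{An asymptotic slope of the $\alpha$-K-energy for the K\"ahler--Yang--Mills equations}, arXiv:2512.12897.
\bibitem[GF]{GF} M. Garcia-Fernandez, \emph{Coupled equations for K\"ahler metrics and Yang--Mills connections}, thesis, Madrid (2009), arXiv:1102.0985.
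\bibitem[GT]{GT} M. Garcia-Fernandez, C. Tipler, \emph{Deformation of complex structures and the coupled K\"ahler--Yang--Mills equations}, arXiv:1301.4480.
\bibitem[Ho]{Ho} Y.-J. Hong, \emph{Stability and existence of critical Kaehler metrics on ruled manifolds}, J. Math. Soc. Japan 60 (2008).
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge (2010).
\bibitem[KT]{KT} J. Keller, C. T{\o}nnesen-Friedman, \emph{Nontrivial examples of coupled equations for K\"ahler metrics and Yang--Mills connections}, Cent. Eur. J. Math. 10 (2012).
\bibitem[Ko]{Ko} S. Ko{\l}odziej, \emph{The Monge--Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. 52 (2003).
\bibitem[Lg]{Lg} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[Lt]{Lt} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
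\bibitem[Liu]{Liu} J. Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture}, arXiv:2608.19301.
\bibitem[LS]{LS} Z. Lu, R. Seyyedali, \emph{Extremal metrics on ruled manifolds}, arXiv:1310.3006.
\bibitem[PS]{PS} D. H. Phong, J. Sturm, \emph{Test configurations for K-stability and geodesic rays}, J. Symplectic Geom. 5 (2007).
\bibitem[PY]{PY} V. P. Pingali, C. Yao, \emph{Uniqueness for the K\"ahler--Yang--Mills equations}, arXiv:2608.24532.
\bibitem[Qu]{Qu} D. Quillen, \emph{Determinants of Cauchy--Riemann operators over a Riemann surface}, Funct. Anal. Appl. 19 (1985).
\bibitem[RS]{RS} A. Ramanathan, S. Subramanian, \emph{Einstein--Hermitian connections on principal bundles and stability}, J. Reine Angew. Math. 390 (1988).
\bibitem[Th]{Th} W. Thurston, \emph{A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. 59 (1986).
\bibitem[UY]{UY} K. Uhlenbeck, S.-T. Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).
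\end{thebibliography}

\end{document}
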